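\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\im}{{\rm i}}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Tr}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Almost global existence and blow-up at resonant masses for Hamiltonian semi-linear Klein-Gordon equations on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Small smooth solutions of Hamiltonian semi-linear Klein-Gordon equations on compact manifolds are known to be almost global when the mass $m$ avoids a null set, which contains every resonant mass. We study what happens inside this set. On round spheres, we prove almost global existence whenever $m^2$ is irrational and not a Liouville number, whether or not $m$ is resonant, and also for some Liouville numbers. We then show that almost global existence does not hold for all masses. At the conformal mass on $\Sp^d$, with $d\geq 41$ odd, there is a smooth nonlinearity for which smooth data of size $\eps$ blow up before time $\eps^{-1-9/d}$. This answers a question of Bambusi, Delort, Gr\'ebert and Szeftel in the negative.
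\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{KG}
(\partial_t^2-\Delta_g+V+m^2)v=-\partial_2f(x,v)
\end{equation}
on a closed Riemannian manifold $(M,g)$ of dimension $d$. Here $m>0$, the potential $V\geq0$ is smooth, and $f\in C^\infty(M\times\R)$ is real valued and $O(v^3)$ at $v=0$. Smooth data of size $\eps$ give a solution up to time $c/\eps$. One speaks of \emph{almost global existence} when, for every $r$, the solution lives up to time $\eps^{-r}$ as soon as the data are small in a high enough Sobolev space.

This paper concerns the masses for which small divisor conditions fail. We prove that on spheres a resonant mass is still almost global under a mild arithmetic condition on $m^2$. We also prove that there is a mass for which almost global existence is false, and the lifespan is then barely longer than $1/\eps$.

\medskip

We first review earlier work. Building on \cite{DS1,DS2,BG}, Bambusi, Delort, Gr\'ebert and Szeftel \cite{BDGS} proved almost global existence on Zoll manifolds for almost every $m$. Bernier, Faou and Gr\'ebert \cite{BFG} treated tori. Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} reached all closed manifolds, again for almost every $m$. These proofs need polynomial lower bounds, at every order, for the nontrivial integer combinations of the linear frequencies. A single exact resonance violates this hypothesis. For an arbitrary mass on tori, Feola and Massetti \cite{FM} obtain lifespans with the power of $\eps$ given by the local theory, multiplied by a constant that grows with the regularity.

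The introduction of \cite{BDGS} asks what happens at the excluded masses, and in particular whether, for $d\geq3$, solutions are almost global for every $m>0$, possibly without staying small. Growth of Sobolev norms has been proved for related models: by Bourgain \cite{Bo} for a spectrally perturbed wave equation on the circle, by Giuliani \cite{Gi} for resonant equations on the circle, and by Kehle and Moschidis \cite{KM} for a quasi-linear equation on Schwarzschild--AdS. The conformal mass on the sphere, at which all frequencies are commensurate, is also a standard model for the instability of anti-de Sitter space \cite{BCE}. These works do not bound the lifespan of \eqref{KG} from above.

\medskip

Our existence proof separates low and high modes, as in \cite{BFG,BBGI}, but it does not try to conserve the actions. The low modes may exchange energy freely, since the Hamiltonian controls them. We only need a finite set of modes that cannot excite the remaining ones, which we call a barrier. To construct barriers, we show that all near resonances at a given scale are exact resonances for a single algebraic mass. An argument in the spirit of Runge's method then shows that these resonances cannot link all dyadic scales. Resonances on the sphere were viewed as a Diophantine problem, for water drops, in \cite{Sh}.

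At the conformal mass the resonances do link all scales. A spatially constant oscillation then pumps a smaller wave to high frequencies. Resonant averaging is a known source of growth for linear equations with periodic potentials, see for instance \cite{Ma}. Here the pump is part of the solution, and the amplified wave focuses at the poles, where a second term of the nonlinearity makes it blow up.

\medskip

Several questions remain. On spheres we do not decide the other rational values of $m^2$, nor the Liouville numbers not covered by theorem \ref{thm1}. We expect every irrational $m^2$ to give almost global existence. Our blow-up example needs a large odd dimension and a nonlinearity built for the purpose. Blow-up for $d=3$, or for a pure power, is left open.

\section{Statement of main results}

\subsection{Almost global solutions}

We consider two spectral assumptions, in which $\kappa>0$ and $c_0$ are rational:
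\begin{align}
\spec(-\Delta_g+V)&\subset\{\kappa n^2+c_0:\ n=0,1,2,\dots\},\tag{S}\\
\spec(-\Delta_g+V)&\subset\{\kappa n+c_0:\ n=0,1,2,\dots\}.\tag{I}
\end{align}
With $V=0$, (S) holds on the unit sphere, because $4n(n+d-1)=(2n+d-1)^2-(d-1)^2$. It also holds on its quotients and on the standard projective spaces. Assumption (I) holds on $\R^d/2\pi\Z^d$, on products of unit spheres, and on compact semisimple Lie groups with the Killing metric. The height $H(P)$ of a polynomial is the largest modulus of its coefficients.

\begin{theorem}\label{thm1}
Assume one of the following.
\begin{itemize}
\item[i)] {\rm(S)} holds, $m^2$ is irrational, and for some $\tau>0$ the number of distinct prime factors of $q$ is bounded over the reduced fractions $p/q$ with $|m^2-p/q|\leq q^{-\tau}$.
\item[ii)] {\rm(I)} holds, and for some $c,\tau>0$ one has $|P(m^2)|\geq cH(P)^{-\tau}$ for all nonzero $P\in\Z[X]$ of degree at most $2$.
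\end{itemize}
Then for all $r\geq2$ and $\sigma>d/2+1$ there is $s_0$ with the following property. For every $s\geq s_0$ and every $f$ as in \eqref{KG}, if $\eps$ is small enough, all real data with $\|v(0)\|_{H^s}+\|\partial_tv(0)\|_{H^{s-1}}\leq\eps$ give a unique solution $v\in C^0H^s\cap C^1H^{s-1}$ on $|t|\leq\eps^{-r}$. On this interval,
\[
\|v(t)\|_{H^\sigma}+\|\partial_tv(t)\|_{H^{\sigma-1}}\leq\eps^{1-1/r}.
\]
\end{theorem}

\noindent{\bf Comments}

The arithmetic condition in i) holds for every irrational number that is not Liouville, since only finitely many fractions occur when $\tau$ is large. It therefore holds for all irrational algebraic numbers. It also holds for Liouville's number $\sum_k10^{-k!}$, whose approximations of large exponent are, with finitely many exceptions, its partial sums. The condition in ii) holds for all algebraic numbers of degree at least $3$.

Exact resonances are allowed. On $\Sp^3$ the frequencies are $\omega_n=\sqrt{n(n+2)+m^2}$. The value $m^2=2\sqrt{21}-6$ gives $\omega_0+\omega_1=\omega_3$, and theorem \ref{thm1} applies to it. The price is that our bound on the solution is weaker than the bounds $C\eps$ of \cite{BDGS,BBGI}.

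\subsection{Blow-up at the conformal mass}

Let $M=\Sp^d$ with $d=2\alpha+1$ odd, and let $V=0$, $m=\alpha$. Denote by $\theta\in[0,\pi]$ the distance to the north pole. Let $Y_n(\theta)$ be the zonal harmonic of degree $n$, normalized in $L^2(\sin^{2\alpha}\theta\,d\theta)$ and with $Y_n(0)>0$. Fix a real $W\in C_0^\infty((0,\pi))$ such that
\begin{equation}\label{W}
\int_0^\pi W\cos(\alpha\theta)\,d\theta\neq0,\qquad \int_0^\pi WY_\alpha\sin^{2\alpha}\theta\,d\theta=0 .
\end{equation}
Such a $W$ exists because the two test functions are not proportional. Put $h(y)=y^2e^{-1/y}$ for $y>0$ and $h(y)=0$ for $y\leq 0$. Let $\beta=1$ if $\alpha$ is even and $\beta=2$ if $\alpha$ is odd. Define $f$ by $f(x,0)=0$ and
\begin{equation}\label{f}
-\partial_2f(x,v)=W(\theta)v^2+h\Big(\frac{v\sin^\beta\theta-1}{\sin^{9\alpha}\theta}\Big).
\end{equation}
The last term vanishes for $v\leq1$. For bounded $v$ it also vanishes near the poles. Hence $f\in C^\infty(\Sp^d\times\R)$, and $f$ has polynomial growth in $v$.

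\begin{theorem}\label{thm2}
Let $d\geq41$ be odd, $m=(d-1)/2$, and let $f$ be given by \eqref{f}. There is a zonal harmonic $Y$ with the following property. For every small $\eps$, and every $\delta\in[\eps^{3/2},2\eps^{3/2}]$ outside a set of measure $O(\eps^2)$, the solution of \eqref{KG} on $\Sp^d$ with data
\[
v(0)=\eps+\delta Y,\qquad\partial_tv(0)=0
\]
blows up in $L^\infty$ before time $\eps^{-1-9/d}$.

If only the quadratic term of \eqref{f} is kept, the solution with these data exceeds $\eps^{-1/d}$ before that time.
\end{theorem}

\noindent{\bf Comments}

These data are $O(\eps)$ in every Sobolev space. The null set of \cite{BDGS,BBGI} therefore cannot be removed, even on a round sphere and even if one asks only for existence. For large $d$ the exponent approaches the exponent $1$ of the local theory.

\subsection{Hamiltonian formalism}

Set $\Lambda=\sqrt{-\Delta_g+V+m^2}$, $\|u\|_\sigma=\|\Lambda^\sigma u\|_{L^2}$ and $u=\Lambda^{1/2}v+\im\Lambda^{-1/2}\partial_tv$. Gradients are taken for the real scalar product of $L^2(M,\mathbb C)$. We put $X_P=-\im\nabla P$ and $\{P,Q\}=dQ\cdot X_P$. Equation \eqref{KG} becomes $\dot u=X_G(u)$, where
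\[
G=G_2+\tilde G,\qquad G_2=\tfrac12\|u\|_{1/2}^2,\qquad \tilde G=\int_Mf(x,\Lambda^{-1/2}\Re u)\,dx .
\]

Fix $\sigma'\geq\sigma>d/2+1$. For $k\geq3$, let $\mathcal P_k$ be the space of real homogeneous polynomials $P$ of degree $k$ on $H^{\sigma-1}$ whose gradient is a bounded polynomial map from $H^{\varsigma-1}$ to $H^\varsigma$, for both $\varsigma=\sigma$ and $\varsigma=\sigma'$. Let $\|P\|$ be the larger of the two norms of the symmetric multilinear map associated with $\nabla P$.

Since $H^{\varsigma-1/2}$ is an algebra, the Taylor terms of $\tilde G$ belong to these spaces. The identity
\[
X_{\{P,Q\}}=[X_P,X_Q]=dX_Q\cdot X_P-dX_P\cdot X_Q
\]
shows that $\{\mathcal P_j,\mathcal P_k\}\subset\mathcal P_{j+k-2}$, with $\|\{P,Q\}\|\leq C\|P\|\|Q\|$.

\subsection{Birkhoff normal form}

\begin{definition}
Let $R\geq3$ be an integer and $B\geq1$. A set $\Lo\subset\spec\Lambda\cap[0,B]$ is an \emph{$(R,B)$-barrier} if
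\begin{equation}\label{barrier}
|\omega-\Omega|\geq1/B,\qquad|\omega+\omega'-\Omega|\geq1/B
\end{equation}
for all $\omega,\omega'\in\spec\Lambda\setminus\Lo$ and all signed sums $\Omega$ of between $1$ and $R$ elements of $\Lo$, repetitions being allowed.
\end{definition}

Resonances inside $\Lo$ are not restricted.

\begin{proposition}\label{prop}
Under the assumptions of theorem \ref{thm1}, for every $R$ there is $K$ such that, for all large $N$, some $(R,N^K)$-barrier contains $\spec\Lambda\cap[0,N]$.
\end{proposition}

Given $\Lo$, write a function as $y+w$, where $y$ is its spectral projection on $\Lo$. For $P\in\mathcal P_k$, expand
\[
P(y+\lambda w)=\sum_{a,b}\lambda^a\bar\lambda^bP^{a,b}(y+w),\qquad\lambda\in\mathbb C.
\]
For $|\lambda|\leq1$ the map $y+w\mapsto y+\lambda w$ is a contraction of every $H^\varsigma$. Hence $\|P^{a,b}\|\leq C_k\|P\|$, with the norm extended by complex linearity. We set
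\[
P^\flat=P^{1,0}+P^{0,1}+P^{2,0}+P^{0,2}\in\mathcal P_k .
\]
The next theorem holds on any closed manifold.

\begin{theorem}\label{thm3}
Given $R,\sigma,\sigma'$ and $f$, there are $c,C>0$ with the following property. For every $B$ and every $(R,B)$-barrier there is a change of variables $u=\Tr(z)$, defined together with its inverse on the ball $B\|\cdot\|_\sigma\leq c$, which turns $\dot u=X_G(u)$ into
\begin{equation}\label{NF}
\dot z=-\im\Lambda z+\sum_{k=3}^RX_{Z_k}(z)+\mathcal R(z).
\end{equation}
Here $Z_k\in\mathcal P_k$, $Z_k^\flat=0$, and
\begin{equation}\label{NFest}
\|Z_k\|\leq CB^{k-3},\qquad\|\mathcal R(z)\|_\sigma\leq CB^{R-2}\|z\|_\sigma^R .
\end{equation}
Moreover, for $\varsigma\in\{\sigma,\sigma'\}$ and $B\|z\|_\varsigma\leq c$,
\begin{equation}\label{Test}
\|\Tr^{\pm1}(z)-z\|_\varsigma\leq CB\|z\|_\varsigma^2 .
\end{equation}
\end{theorem}

\section{Proof of the main results}

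Subsections \ref{arith}--\ref{pf1} prove theorem \ref{thm1}. Subsections \ref{casc} and \ref{pf2} prove theorem \ref{thm2} and are independent of the others.

\subsection{Arithmetic of the frequencies}\label{arith}

Put $\xi_0=(m^2+c_0)/\kappa$. Let $\mathcal A$ be the set of integers $a\geq0$ such that $\kappa a+c_0\in\spec(-\Delta_g+V)$. Under (S) it consists of squares. Up to the factor $\sqrt\kappa$, which we ignore, the frequencies are the $\omega_a(\xi_0)$, where
\[
\omega_a(\xi)=\sqrt{a+\xi},\qquad a\in\mathcal A .
\]
The real numbers $\xi$ used below satisfy $|\xi-\xi_0|\leq m^2/2\kappa$, so $a+\xi$ is bounded away from $0$.

A rational affine map changes denominators and heights by bounded factors. The hypotheses on $m^2$ therefore hold for $\xi_0$, with other constants. Let $\nu$ be the bound on the number of prime factors in case i), and $\nu=0$ in case ii). Fix $R$ and set
\[
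D=2^{R+1},\qquad\Gamma=4R^2,\qquad L=2^{D+\nu+2}+1 .
\]
For large $Y$ we have
\begin{equation}\label{far}
a>\Gamma Y\quad\Longrightarrow\quad\omega_a(\xi)\geq1+R\max_{b\leq Y}\omega_b(\xi).
\end{equation}

A \emph{combination of size $X$} is a function $\phi=\sum k_a\omega_a$ with $a\leq X$, $k_a\in\Z$ and $1\leq\sum|k_a|\leq R+2$. We say that $\xi$ has \emph{complexity $H$} if it is a root of a nonzero integer polynomial of degree at most $D$ and height at most $H$. Then $q\xi$ is an algebraic integer for some integer $1\leq q\leq H$, and the conjugates of $\xi$ have modulus at most $2H$.

We use two classical facts \cite[Appendix A]{Bu}. Distinct complex numbers of complexity $H\geq2$ are at distance at least $H^{-C}$, with $C=C(D)$. The minimal polynomial of such a number has height at most $CH$.

\begin{lemma}\label{common}
There is $C_1\geq1$ such that the following holds for every large $A$, and then for every large $X$. Call a combination $\phi$ of size $X$ \emph{small} if $|\phi(\xi_0)|\leq X^{-A}$. If small combinations exist, they all vanish at one real number $\xi$, and
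\begin{equation}\label{close}
|\xi-\xi_0|\leq X^{-(A-C_1)/D}.
\end{equation}
If one of them has size $X_1\geq2$, then $\xi$ has complexity $X_1^{C_1}$.
\end{lemma}

\begin{proof}
Let $P_\phi(Z)$ be the product of $\sum\pm k_a\sqrt{a+Z}$ over all choices of signs for the nonzero terms. It is even in each square root, so $P_\phi\in\Z[Z]$, and its degree is at most $D$. It is nonzero, because square roots with different branch points are linearly independent. If $\phi$ has size $X_1$, the height of $P_\phi$ is at most $X_1^{C_1}$.

If $\phi$ is small, then $|P_\phi(\xi_0)|\leq X^{C_1-A}$, after enlarging $C_1$. The leading coefficient is a nonzero integer, so some complex root $\xi_\phi$ satisfies \eqref{close}. For large $A$, the separation bound forces all the $\xi_\phi$ and their complex conjugates to coincide. Call their common value $\xi$.

For a small $\phi$ we have $|\phi(\xi)|\leq X^{-A}+C|\xi-\xi_0|$. On the other hand, with $q\leq X^{C_1}$ as above, $q\phi(\xi)$ is an algebraic integer of degree at most $2D^2$. Its conjugates are bounded by $X^C$, with $C$ independent of $A$. For large $A$ its norm has modulus less than $1$, so $\phi(\xi)=0$.
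\end{proof}

For a real algebraic $\xi$, put $F=\Q(\xi)$. We say that $a,b\in\mathcal A$ are in the same \emph{class} if $\omega_a(\xi)\omega_b(\xi)\in F$. Square roots of elements in distinct classes of $F^*/F^{*2}$ are linearly independent over $F$. Hence, if a combination vanishes at $\xi$, its terms in any one class add up to zero.

\begin{lemma}\label{gap}
There is a finite set $\mathcal F\subset\Q$ with the following property. Let $H$ be large, $Y=H^6$, and let $\xi$ be real of complexity $H$. Assume one of the following:
\begin{itemize}
\item[a)] $\deg\xi\geq3$;
\item[b)] {\rm(S)} holds and $\deg\xi\geq2$;
\item[c)] {\rm(S)} holds, $\xi=p/q\notin\mathcal F$ is a reduced fraction, and $q$ has at most $\nu$ distinct prime factors.
\end{itemize}
Then every class has fewer than $L$ elements in $[Y,\Gamma^LY]$.
\end{lemma}

\begin{proof}
Suppose a class has $L$ elements in this interval, and fix one of them, $a_0$. We write $\omega_a$ for $\omega_a(\xi)$. For $a,b\in[Y,\Gamma^LY]$ and complex $|Z|\leq2H$, the principal square roots satisfy
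\begin{equation}\label{exp}
\sqrt{a+Z}\sqrt{b+Z}=\sqrt{ab}+\frac{a+b}{2\sqrt{ab}}\,Z+O(|Z|^2/Y).
\end{equation}

\emph{Cases a) and b).} For $a$ in the class and an embedding $\iota:F\to\mathbb C$, we have
\[
\iota(\omega_{a_0}\omega_a)=\pm\sqrt{a_0+\iota\xi}\,\sqrt{a+\iota\xi}.
\]
There are at most $2^D$ patterns of signs, so two elements $a\neq b$ have the same pattern. Then $\eta=\omega_a\omega_b\in F$ satisfies $\iota\eta=\sqrt{a+\iota\xi}\sqrt{b+\iota\xi}$ for every $\iota$. Also $q\eta$ is an algebraic integer whenever $q\xi$ is.

In case a), consider the $3\times3$ minors $\Delta$ of the matrix with rows $(1,\iota\xi,\iota\eta)$. By \eqref{exp}, $|q^2\Delta|\leq CH^5/Y<1$. Each $q^2\Delta$ is an algebraic integer whose conjugates have the same form up to sign. All these minors therefore vanish. The embeddings of a $\Q$-basis of $F$ form an invertible matrix, so $1,\xi,\eta$ are linearly dependent over $\Q$. Thus $\eta=\lambda+\mu\xi$ with $\lambda,\mu\in\Q$, and
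\[
(\lambda+\mu\xi)^2=(a+\xi)(b+\xi).
\]
Since $\deg\xi\geq3$, this is an identity of polynomials. It forces $a=b$, a contradiction.

In case b), $\sqrt{ab}$ is an integer. The same argument, applied to the $2\times2$ minors of the matrix with rows $(\iota\xi,\iota\eta-\sqrt{ab})$, gives $\eta=\sqrt{ab}+\mu\xi$ with $\mu\in\Q$. Squaring and dividing by $\xi$, we get
\[
(\mu^2-1)\xi=a+b-2\mu\sqrt{ab}.
\]
As $\xi$ is irrational, $\mu=\pm1$, and again $a=b$.

\emph{Case c).} We put $0$ in $\mathcal F$. For $a,b$ in the class, $x_{ab}=q\omega_a\omega_b$ is rational and its square is $(qa+p)(qb+p)$. So $x_{ab}$ is an integer with $x_{ab}^2\equiv p^2\pmod q$. This congruence has at most $2^{\nu+1}$ solutions. Hence three distinct elements $a_1,a_2,a_3$ give the same residue $x_{a_0a_i}$ modulo $q$. From $x_{a_0a_i}x_{a_0a_j}=(qa_0+p)x_{a_ia_j}$ we get $x_{a_ia_j}\equiv p\pmod q$. Therefore
\[
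e_{ij}=\omega_{a_i}\omega_{a_j}-\sqrt{a_ia_j}-\xi
\]
is an integer. By \eqref{exp} it is bounded independently of $H$ and $\xi$. It vanishes only if $\xi(\sqrt{a_i}-\sqrt{a_j})^2=0$, that is, only for $i=j$.

The $3\times3$ matrix $(\xi+e_{ij})$ is a difference of two matrices of rank one, so it is singular. Its determinant equals $2e_{12}e_{13}e_{23}+n\xi$, where $n$ is a bounded integer. Since $e_{12}e_{13}e_{23}\neq0$, this confines $\xi$ to a finite set, which we include in $\mathcal F$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop}]
It suffices to find, for large $N$, a set $\Lo\subset\mathcal A$ that contains $\mathcal A\cap[0,N]$, is bounded by a power of $N$, and satisfies \eqref{barrier} with $B$ a power of $N$. Put
\[
H=(\Gamma N)^{C_1},\qquad Y=H^6,\qquad X=\Gamma^LY,
\]
and apply lemma \ref{common} with $A$ large in terms of $R$ and $\tau$. The expressions in \eqref{barrier} are $\phi=\omega_a-\Omega$ and $\phi=\omega_a+\omega_b-\Omega$, with $a,b\notin\Lo$. They are nontrivial combinations, since $\omega_a$ has a positive coefficient.

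Suppose first that no combination of size $\Gamma N$ is small. Take $\Lo=\mathcal A\cap[0,N]$. If $a$ or $b$ exceeds $\Gamma N$, then $\phi(\xi_0)\geq1$ by \eqref{far}. Otherwise $|\phi(\xi_0)|>X^{-A}$.

In the remaining case, the number $\xi$ of lemma \ref{common} has complexity $H$. We check that lemma \ref{gap} applies. Under ii), if $\deg\xi\leq2$, its minimal polynomial $P$ would satisfy
\[
c(CH)^{-\tau}\leq|P(\xi_0)|\leq CH|\xi-\xi_0|,
\]
which contradicts \eqref{close}. So a) holds. Under i), either b) holds, or $\xi=p/q$ with $q\leq H$. In the latter case \eqref{close} gives $|\xi_0-p/q|\leq q^{-\tau}$, so $q$ has at most $\nu$ prime factors. Moreover $\xi\notin\mathcal F$ for large $N$, because $\xi_0$ is irrational. So c) holds.

Each class $\mathcal C$ therefore misses an interval $(Y_{\mathcal C},\Gamma Y_{\mathcal C}]$, where $Y_{\mathcal C}=\Gamma^iY$ for some $0\leq i<L$. Set
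\[
\Lo=\bigcup_{\mathcal C}\ \mathcal C\cap[0,Y_{\mathcal C}].
\]
If $a$ or $b$ exceeds $X$, then $\phi(\xi_0)\geq1$ by \eqref{far}. Otherwise $\phi$ has size $X$. If it were small, it would vanish at $\xi$, and so would the sum of its terms in the class $\mathcal C$ of $a$. But $a>\Gamma Y_{\mathcal C}$, while the terms of $\Omega$ in that class have indices at most $Y_{\mathcal C}$. By \eqref{far} this sum is positive. Hence $|\phi(\xi_0)|>X^{-A}$.
\end{proof}

\subsection{Proof of theorem \ref{thm3}}

We solve the homological equation by a time integral, as in the classical proof of Bohr's inequality. The loss is then the same in every Sobolev space.

\begin{lemma}\label{hom}
For $P\in\mathcal P_k$ with $k\leq R$, there is $\chi\in\mathcal P_k$ such that $\|\chi\|\leq CB\|P\|$ and $[X_\chi,X_{G_2}]=-X_{P^\flat}$ on $H^\sigma$.
\end{lemma}

\begin{proof}
Take a real Schwartz function $\psi$ with $\int\psi=1$ and $\operatorname{supp}\hat\psi\subset(-1,1)$. The function $\zeta(t)=\int_{-\infty}^t\psi-\mathbf 1_{t>0}$ is integrable. Set
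\[
\chi(u)=\int_\R\zeta(t/B)\,P^\flat(e^{-\im t\Lambda}u)\,dt .
\]
Since $e^{-\im t\Lambda}$ is an isometry of each $H^\varsigma$, we have $\|\chi\|\leq CB\|P\|$.

If $u$ is a finite sum of eigenfunctions, $t\mapsto P^\flat(e^{-\im t\Lambda}u)$ is a trigonometric polynomial. By \eqref{barrier} its frequencies have modulus at least $1/B$, so its integral against $\psi(t/B)$ vanishes. Integrating by parts and using density, we obtain
\[
\chi(e^{-\im t\Lambda}u)-\chi(u)=\int_0^tP^\flat(e^{-\im t'\Lambda}u)\,dt' .
\]
Take gradients and differentiate at $t=0$, in $H^{\sigma-1}$. This gives $\im\Lambda X_\chi+dX_\chi\cdot(-\im\Lambda u)=X_{P^\flat}$, which is the claim.
\end{proof}

By Taylor's formula, $X_G$ has the form \eqref{NF} with the bounds \eqref{NFest}, but without the conditions $Z_k^\flat=0$. Suppose these conditions have been achieved for $k<j$, where $3\leq j\leq R$. Apply lemma \ref{hom} to $P=Z_j$. It gives $\chi$ with $\|\chi\|\leq CB^{j-2}$.

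Let $\Phi^t$ be the flow of $X_\chi$. On the ball $B\|z\|_\varsigma\leq c$ we have $\|X_\chi(z)\|_\varsigma\leq CB\|z\|_\varsigma^2$ and $\|dX_\chi(z)\|\leq CB\|z\|_\varsigma$. This holds for $\varsigma=\sigma-1,\sigma,\sigma'$. Hence $\Phi^t$ is defined for $|t|\leq1$ on a smaller ball, satisfies \eqref{Test}, and has a differential close to the identity.

The pull-back of a vector field $X$ satisfies
\[
\frac d{dt}(\Phi^t)^*X=(\Phi^t)^*[X_\chi,X].
\]
For $X=X_{G_2}$ this identity holds on $H^\sigma$ with values in $H^{\sigma-1}$, and the bracket is $-X_{Z_j^\flat}$. Expand $(\Phi^1)^*X_{G_2}$ and each $(\Phi^1)^*X_{Z_k}$ by Taylor's formula in $t$, stopping at the first bracket whose Hamiltonian has degree greater than $R$.

The terms of degree less than $j$ are unchanged, and $Z_j$ is replaced by $Z_j-Z_j^\flat$. Each bracket with $\chi$ raises the degree by $j-2$ and the norm by a factor at most $CB^{j-2}$. So a term of degree $k$ still has norm at most $CB^{k-3}$. The integral remainders and $(\Phi^1)^*\mathcal R$ are then bounded in $H^\sigma$ by $CB^{R-2}\|z\|_\sigma^R$. Composing the maps $\Phi^1$ for $j=3,\dots,R$ gives $\Tr$. \qed

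\subsection{Proof of theorem \ref{thm1}}\label{pf1}

Choose an integer $R$ with $R/4\geq r(2\sigma+2)+1$, and let $K$ be given by proposition \ref{prop}. Put
\[
T=\eps^{-r},\qquad B=\eps^{-1/(2r\sigma)}\leq\eps^{-1/4},\qquad N=B^{1/K}.
\]
Choose $\sigma'$, independent of $\eps$, so that $N^{\sigma-\sigma'}\leq\eps^{R/4}$, and let $s_0=\sigma'+1$. Apply theorem \ref{thm3} to a barrier containing $\spec\Lambda\cap[0,N]$, and write $z=\Tr^{-1}(u)=y+w$.

By \eqref{Test}, $\|z(0)\|_{\sigma'}\leq C\eps$. Since $w$ has frequencies above $N$, we get $\|w(0)\|_\sigma\leq C\eps^{R/4}$. Set
\[
E=\|w\|_\sigma+T^\sigma\|w\|_0 .
\]
We work on a subinterval of $[0,T]$, starting at $0$, on which
\begin{equation}\label{boot}
\|z\|_\sigma\leq\eps^{1/2},\qquad E\leq T^{-\sigma-1}.
\end{equation}
There $B\|z\|_\sigma\leq\eps^{1/4}$ and $\|\mathcal R(z)\|_\sigma\leq C\eps^{R/4}$.

Consider the equation for $w$. The terms $Z_k^{0,0}$ do not contribute, and $Z_k^\flat=0$. The terms $Z_k^{a,b}$ with $a+b\geq3$ contribute $O(\|w\|_\sigma^2)$ in $H^\sigma$. The terms $Z_k^{1,1}$ contribute $O(\|w\|_{\sigma-1})$ in $H^\sigma$. They are invariant under $w\mapsto e^{\im\lambda}w$, $\lambda\in\R$, so they do not change $\|w\|_0$. Differentiating the norms of $e^{\im t\Lambda}w$, we find
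\begin{align*}
\tfrac d{dt}\|w\|_0&\leq C(\|w\|_\sigma^2+\eps^{R/4}),\\
\tfrac d{dt}\|w\|_\sigma&\leq C(\|w\|_{\sigma-1}+\|w\|_\sigma^2+\eps^{R/4}).
\end{align*}
By interpolation $\|w\|_{\sigma-1}\leq E/T$, and by \eqref{boot} $T^\sigma E^2\leq E/T$. Thus $\dot E\leq CE/T+CT^\sigma\eps^{R/4}$. Gronwall's lemma gives
\[
E\leq CT^{\sigma+1}\eps^{R/4}\leq C\eps\,T^{-\sigma-1}.
\]

The Hamiltonian is conserved and $\|v\|_{L^\infty}$ is small, so $\|u\|_{1/2}\leq C\eps$. The frequencies of $y$ are at most $B$, so \eqref{Test} gives
\[
\|y\|_\sigma\leq CB^\sigma\eps+CB\|z\|_\sigma^2\leq CB^\sigma\eps+C\eps^{1/4}\|z\|_\sigma .
\]
Therefore $\|z\|_\sigma\leq C\eps^{1-1/(2r)}$, and both bounds in \eqref{boot} are improved.

An $H^s$ solution continues as long as $v$ is bounded. The solution thus exists on $[0,T]$ and satisfies $\|u\|_\sigma\leq C\eps^{1-1/(2r)}$. Negative times are treated in the same way. \qed

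\subsection{A cascade at the conformal mass}\label{casc}

From now on all functions are zonal on $\Sp^d$, and $\Lambda Y_n=\omega_nY_n$ with $\omega_n=n+\alpha\in\Z$. In this subsection $v$ solves the quadratic equation
\begin{equation}\label{quad}
(\partial_t^2+\Lambda^2)v=Wv^2 .
\end{equation}
The number $\gamma=\alpha-\beta$ is odd. Write $\gamma=2k+3$, so that $k\geq8$.

We use standard facts on Gegenbauer polynomials \cite[\S\S4.7, 7.33, 8.21]{Sz}. First,
\begin{equation}\label{geg}
|\partial_\theta^jY_n|\leq C\omega_n^j\min(\omega_n,1/\sin\theta)^\alpha\quad(j=0,1),\qquad Y_n(0)\geq c\,\omega_n^\alpha .
\end{equation}
Second, Darboux's formula states that, for some smooth function $\rho$ and uniformly on compact subsets of $(0,\pi)$,
\begin{equation}\label{darboux}
\sin^\alpha\theta\;Y_n(\theta)=\sqrt{2/\pi}\,\Re\big[e^{\im(\omega_n\theta-\pi\alpha/2)}(1+\rho(\theta)/\omega_n)\big]+O(\omega_n^{-2}).
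\end{equation}

Put $a=e^{\im t\Lambda}u$. Then $v=S_ta$, where $S_ta=\Re\Lambda^{-1/2}e^{-\im t\Lambda}a$, and \eqref{quad} becomes
\[
\dot a=Q_t(a,a),\qquad Q_t(a,b)=\im e^{\im t\Lambda}\Lambda^{-1/2}(W\,S_ta\,S_tb).
\]
The map $Q_t$ is symmetric, real bilinear and $2\pi$-periodic in $t$. For a parameter $N\geq1$ and $a=\sum a_nY_n$, define
\[
|a|_N^2=\sum_n\mu_n|a_n|^2,\qquad\mu_n=(1+\omega_n^2/N^2)^{\alpha+1}.
\]
Uniformly in $N$, this norm is equivalent to $\|a\|_0+N^{-\alpha-1}\|a\|_{\alpha+1}$.

Near the support of $W$, zonal functions are functions of one variable, for which $H^{j+1/2}\subset W^{j,4}$. The Leibniz and Gagliardo--Nirenberg inequalities thus give, for all integers $j\geq0$,
\[
\|Q_t(a,b)\|_j\leq C_j(\|a\|_j\|b\|_0+\|a\|_0\|b\|_j).
\]
In particular, a solution with smooth data stays smooth while $\|a\|_0$ is bounded. Moreover, uniformly in $t$ and $N$,
\begin{equation}\label{bil}
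|Q_t(a,b)|_N\leq C|a|_N|b|_N .
\end{equation}
By \eqref{geg} and the Cauchy--Schwarz inequality,
\begin{equation}\label{sup}
\begin{gathered}
|\sin^\beta\theta\,S_ta|\leq CN^\gamma|a|_N,\qquad|\sin^\alpha\theta\,S_ta|\leq CN^{1/2}|a|_N,\\
|\nabla_{t,\theta}(\sin^\beta\theta\,S_ta)|\leq CN^{\gamma+1}|a|_N .
\end{gathered}
\end{equation}

Let $\bar Q$ be the time average of $Q_t$. Let $e$ be the constant function $\sqrt\alpha$, so that $S_te=\cos\alpha t$. Since $\omega_n+\omega_{n'}>\alpha$ for all $n,n'$, no term in $\bar b$ survives the averaging of $Q_t(e,b)$. We get
\[
2\bar Q(e,b)=\im Jb,\qquad JY_n=J_nY_{n+\alpha}+J_{n-\alpha}Y_{n-\alpha},
\]
where $J_n=0$ for $n<0$ and otherwise
\[
J_n=\frac1{2\sqrt{\omega_n\omega_{n+\alpha}}}\int_0^\pi WY_nY_{n+\alpha}\sin^{2\alpha}\theta\,d\theta .
\]
The second condition in \eqref{W} says that $J_0=0$. Hence $\bar Q(e,e)=0$. The first condition and \eqref{darboux} give
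\begin{equation}\label{Jasy}
J_n=\frac{c_W}{n}\Big(1+\frac{c_W'}n+O(n^{-2})\Big),\qquad c_W\neq0 .
\end{equation}
Let $n_0-\alpha$ be the largest multiple of $\alpha$ at which $J_n$ vanishes. Define
\[
z(\tau)=e^{\im\tau J}Y_{n_0},\qquad Y=\omega_{n_0}^{-1/2}Y_{n_0}.
\]

\begin{lemma}\label{lin}
There are $c_1,C>0$ such that, for all $N\geq1$,
\[
|e^{\im\tau J}b|_N\leq C|b|_N\quad\text{for }|\tau|\leq2N^2,\qquad
\max_{t,\theta}\ \sin^\beta\theta\;S_tz(N^2)\geq c_1N^{2k}.
\]
\end{lemma}

\begin{proof}
The operator $J$ is symmetric, and $|J_n|\,|\mu_{n+\alpha}-\mu_n|\leq CN^{-2}\mu_n$. Hence $\frac d{d\tau}|b|_N^2\leq CN^{-2}|b|_N^2$ along $e^{\im\tau J}$, which proves the first bound.

Put $K_j=J_{n_0+j\alpha}$. Then $K_{-1}=0$ and $K_j\neq0$ for $j\geq0$. We have $z=\sum_{j\geq0}z_jY_{n_0+j\alpha}$, with
\[
\dot z_j=\im(K_jz_{j+1}+K_{j-1}z_{j-1}).
\]
The $z_j$ decay rapidly, because $J$ is bounded on every Sobolev space. For $l\geq0$ define sequences $(\chi^l_j)_{j\geq0}$ by
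\[
K_j\chi^l_{j+1}+K_{j-1}\chi^l_{j-1}=\chi_j^{l-1},
\]
with $\chi^{-1}=0$, $\chi_0^0=1$, and $\chi_0^l=0$ for $l\geq1$.

By \eqref{Jasy}, $K_{j-1}/K_j=1+1/j+O(j^{-2})$. So for $j\geq1$,
\[
|\chi^l_{j+1}|\leq(1+1/j+Cj^{-2})|\chi^l_{j-1}|+Cj|\chi_j^{l-1}| .
\]
The product of the first factor over every second index from $i$ to $j$ is at most $C(j/i)^{1/2}$. Induction on $l$ gives $|\chi_j^l|\leq C_l(1+j)^{2l+1/2}$.

The moments $M_l=\sum_jz_j\chi_j^l$ satisfy $\dot M_0=0$ and $\dot M_l=\im M_{l-1}$. Therefore $M_k(\tau)=(\im\tau)^k/k!$. Since $\sum(1+j)^{-3/2}$ converges, there is an index $n=n_0+j\alpha$ with
\[
|z_j(N^2)|\geq cN^{2k}\omega_n^{-2k-2}.
\]

By \eqref{geg}, $Y_n(\theta_n)\geq c\omega_n^\alpha$ at $\theta_n=c'/\omega_n$, if $c'$ is small. The function $t\mapsto\sin^\beta\theta_n\,(S_tz(N^2))(\theta_n)$ is real, $2\pi$-periodic and of mean zero. Its Fourier coefficient of index $\omega_n$ has modulus at least
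\[
cN^{2k}\omega_n^{\gamma-2k-5/2}\geq cN^{2k}.
\]
The maximum of such a function is at least half the modulus of any of its Fourier coefficients.
\end{proof}

We now fix the parameters by
\[
c_1\eps^{3/2}N^{2k}=4,\qquad T=N^2/\eps=C\eps^{-1-3/(2k)}.
\]
Since $k\geq8$, as $\eps\to0$ we have
\begin{equation}\label{par}
\eps^{1/2}N^5\to0,\qquad T\leq\eps^{-5/4},\qquad \eps^{3/2}N^\gamma=CN^3 .
\end{equation}

\begin{proposition}\label{bg}
Let $\eps$ be small and $\delta\in[\eps^{3/2},2\eps^{3/2}]$. The solution $v$ of \eqref{quad} with data $(\eps+\delta Y,0)$ is smooth on $[0,2T]$. On this interval, $\varphi=v\sin^\beta\theta$ satisfies
\begin{gather}
|\varphi|\leq C\eps\sin^{-\gamma}\theta,\qquad|\nabla_{t,\theta}\varphi|\leq\eps^{-1/2},\label{phi1}\\
|\delta\partial_\delta\varphi-\varphi|\leq1/4,\qquad\max_{0\leq t\leq T}\max_\theta\varphi\geq3 .\label{phi2}
\end{gather}
\end{proposition}

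\begin{proof}
Write $a=\eps e+b$, so that $b(0)=\delta Y_{n_0}$. The operator $\hat Q_t=\int_0^t(Q_{t'}-\bar Q)\,dt'$ is periodic, so it also satisfies \eqref{bil}. All error terms below are measured in $|\cdot|_N$.

Assume $|b|_N\leq C_2\delta$, where $C_2$ is twice the bound for $|z(\tau)|_N$ given by lemma \ref{lin}. Then $\tilde b=b-\hat Q_t(a,a)=b+O(\eps^2)$ satisfies
\[
\partial_t\tilde b=\bar Q(a,a)-2\hat Q_t(a,\dot a)=\im\eps Jb+\bar Q(b,b)+O(\eps^3)=\im\eps J\tilde b+O(\eps^3).
\]
Lemma \ref{lin} and Duhamel's formula give, for $t\leq2T$,
\begin{equation}\label{app1}
|b(t)-\delta z(\eps t)|_N\leq C\eps^2N^2=o(\delta).
\end{equation}
This improves the assumption on $b$, so the solution exists on $[0,2T]$.

Next, $a'=\partial_\delta a$ solves $\dot a'=2Q_t(a,a')$ with $a'(0)=Y_{n_0}$. The function $\tilde a=a'-2\hat Q_t(a,a')=a'+O(\eps|a'|_N)$ satisfies
\[
\partial_t\tilde a=2\bar Q(a,a')+O(\eps^2|a'|_N)=\im\eps J\tilde a+O(\delta|\tilde a|_N).
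\]
Since $\delta T\leq2\eps^{1/2}N^2\to0$, we obtain
\begin{equation}\label{app2}
|a'(t)-z(\eps t)|_N\leq C\eps^{1/2}N^2 .
\end{equation}

We have $\varphi=\sin^\beta\theta\,(\eps\cos\alpha t+S_tb)$ and $|b|_N\leq C\delta$. Thus \eqref{phi1} follows from \eqref{sup}, because $N^{1/2}\delta=o(\eps)$ and $N^{\gamma+1}\delta\leq CN^4=o(\eps^{-1/2})$.

By \eqref{app1}, \eqref{app2} and \eqref{sup}, both $\varphi$ and $\delta\partial_\delta\varphi$ differ from $\delta\sin^\beta\theta\,S_tz(\eps t)$ by at most
\[
\eps+C\eps^2N^{\gamma+2}=\eps+C\eps^{1/2}N^5=o(1).
\]
For $T-2\pi\leq t\leq T$ we have $|z(\eps t)-z(N^2)|_N\leq C\eps$, so $z(\eps t)$ may be replaced there by $z(N^2)$ at a cost $o(1)$. Lemma \ref{lin} and the inequality $c_1\delta N^{2k}\geq4$ now give \eqref{phi2}.
\end{proof}

\subsection{Proof of theorem \ref{thm2}}\label{pf2}

We keep the notation $v,\varphi$ of proposition \ref{bg}. Since $2k\geq(d-11)/2$ and $d\geq41$, we have $3/(2k)<9/d$. Hence $2T<\eps^{-1-9/d}$ for small $\eps$.

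By \eqref{phi1}, any point at which $\varphi\geq1$ satisfies
\begin{equation}\label{loc}
c\eps^{1/2}\leq\sin\theta\leq C\eps^{1/\gamma}.
\end{equation}
For the lower bound we used that $\varphi$ vanishes at the poles. Such a point exists by \eqref{phi2}, and there $v\geq c\eps^{-1/\gamma}\geq\eps^{-1/d}$. This proves the last assertion of the theorem.

The second term of \eqref{f} starts to act when $\varphi$ reaches $1$. We first choose $\delta$ so that this level is crossed by a definite margin. Put $\ell=\eps^{3/4}$ and $\eta=\eps^{5/2}$. For integers $0\leq i\leq T/\ell$, let $m_i(\delta)$ be the maximum of $\varphi$ over $[i\ell,(i+1)\ell]\times[0,\pi]$.

By \eqref{phi2}, $\partial_\delta\varphi\geq\eps^{-3/2}/8$ wherever $\varphi\geq1/2$. So the set of $\delta$ for which $|m_i(\delta)-1|\leq\eta$ has diameter at most $16\eta\eps^{3/2}$. There are at most $2\eps^{-2}$ indices $i$. The union of these sets therefore has measure $O(\eps^2)$, and we take $\delta$ outside it.

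Let $i$ be the first index with $m_i>1+\eta$, and put $t_0=i\ell$. Then $\varphi<1$ on $[0,t_0]$, and
\[
\varphi(t_1,\theta_1)>1+\eta\quad\text{for some }t_1\in[t_0,t_0+\ell]\text{ and some }\theta_1 .
\]

Suppose that the solution $\tilde v$ of \eqref{KG}, \eqref{f} stays bounded on $[0,2T]$. Then it is smooth and zonal. By uniqueness, $\tilde v=v$ on $[0,t_0]$. We derive a contradiction by a comparison argument in the manner of Keller \cite{Ke}. Put $\ell'=\eps^3/4$ and consider the triangles
\[
\mathcal D_j=\{t_j\leq t\leq t_1+\ell'-|\theta-\theta_1|\},\qquad j=0,1 .
\]
By \eqref{loc}, on $\mathcal D_0$ we have $W=0$ and $\sin\theta=(1+o(1))\sin\theta_1$. The function $\psi=\sin^\alpha\theta\,(\tilde v-v)$ has zero data at $t_0$. On $\mathcal D_0$ it solves
\[
\psi_{tt}-\psi_{\theta\theta}+U\psi=F,\qquad U=\frac{\alpha(\alpha-1)}{\sin^2\theta},\qquad F=\sin^\alpha\theta\;h(y)\geq0,
\]
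where $y=(\tilde v\sin^\beta\theta-1)\sin^{-9\alpha}\theta$.

For $X\in\mathcal D_j$, let $\mathcal E_jF(X)$ be half the integral of $F$ over the backward light cone of $X$ in $\mathcal D_j$. D'Alembert's formula reads $\psi=\mathcal E_0F-\mathcal E_0(U\psi)$. Since $F\geq0$, we have $\mathcal E_0F\leq\mathcal E_0F(X)$ throughout the backward cone of $X$. Moreover $\ell^2\sup U\leq C\eps^{1/2}$. It follows that $|\psi|\leq2\mathcal E_0F(X)$ in this cone, and then that
\[
\psi(X)\geq\tfrac12\mathcal E_0F(X)\geq0 .
\]

On $\mathcal D_1$, \eqref{phi1} gives $\varphi\geq1+\eta/2$. We also have
\[
y=(\varphi-1)\sin^{-9\alpha}\theta+\psi\sin^{\beta-10\alpha}\theta .
\]
By \eqref{loc}, this implies $y\geq y_0:=c\eps^{-13/2}\geq1$ on $\mathcal D_1$. Since $h(y)\geq y^2/3$ for $y\geq1$, we obtain
\[
y\geq y_0+c\,\mathcal E_1(y^2)\qquad\text{on }\mathcal D_1 .
\]
The minimum $\underline y(t)$ of $y$ over the slice of $\mathcal D_1$ at time $t$ therefore satisfies
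\[
\underline y(t)\geq y_0+c\int_{t_1}^t(t-t')\,\underline y(t')^2\,dt',\qquad t_1\leq t\leq t_1+\ell' .
\]
So $\underline y$ dominates the solution of $\ddot\lambda=c\lambda^2$ with $\lambda(t_1)=y_0$ and $\dot\lambda(t_1)=0$. That solution blows up after a time $Cy_0^{-1/2}=C\eps^{13/4}$, which is less than $\ell'$. This contradicts the boundedness of $\tilde v$. \qed

\end{document}
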